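\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\mean}{\mathrm{mean}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\poly}{\mathrm{poly}}

\begin{document}

\title{Deterministic Arboricity Coloring in Nearly Logarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a network on $n$ vertices whose edges can be partitioned into
$\alpha$ forests. Then $G$ can be colored with $2\alpha$ colors, and randomized
distributed algorithms find a coloring with $O(\alpha)$ colors in nearly
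logarithmic time. For general $\alpha$, the known deterministic algorithms need
about $\log^2 n$ rounds. We give a deterministic algorithm in the LOCAL model
which, for any constant $\eps>0$ and every $\alpha$, colors $G$ with at most
$(2+\eps)\alpha+1$ colors in $O(\log n\,(\log\log n)^3)$ rounds. As a function
of $n$, this is optimal up to the $(\log\log n)^3$ factor.

The algorithm rests on a deterministic form of randomized rounding for
{\em local packing problems}. Each vertex picks one of $q$ options, and each
constraint counts certain choices made in one neighborhood. If the expected
counts under a random choice are at most $\mu$, where $\mu$ is at least
polylogarithmic, we find in $O(\log n\,(\log\log n)^2)$ rounds a choice in which
{\em every} count exceeds its expectation by at most $\eps\mu$. The running time
depends neither on $q$ nor on the degrees.
\end{abstract}

\section{Introduction}\label{Sec:intro}
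Many distributed algorithms begin by cutting the input into small pieces at
random. Each vertex joins one of $q$ classes, a Chernoff bound shows that all
neighborhoods are divided about evenly, and the classes are then handled in
parallel. This step needs no communication. Doing the same without random bits
has been much more expensive. The general methods either decompose the whole
network into clusters, or halve the number of available classes again and again.
When $q$ is polynomial in the number $n$ of vertices, both approaches take about
$\log^2 n$ rounds or more.

In this work, we consider a classical problem for which this step is the
bottleneck. The {\em arboricity} $\alpha$ of a graph is the least number of
forests into which its edges can be partitioned. Such a graph has a proper
coloring with $2\alpha$ colors, however large its degrees are, and cliques show
that $2\alpha$ colors can be necessary. Barenboim and Elkin~\cite{BE10} began the
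study of distributed algorithms that use $O(\alpha)$ colors. Such algorithms need
$\Omega(\log n)$ rounds already on forests~\cite{Lin92}. With randomness this bound can
be nearly matched for every $\alpha$~\cite{GL17}. Without randomness, it was
known to be nearly achievable only for small $\alpha$.

We close this gap up to a $\poly(\log\log n)$ factor. For every $\alpha$ and
every constant $\eps>0$, we compute a coloring with at most $(2+\eps)\alpha+1$
colors deterministically in $O(\log n\,(\log\log n)^3)$ rounds
(Theorem~\ref{thm:color}). To do so, we show that the random partition above,
and more generally any random choice that only has to keep local counts near
their expectations, can be derandomized in $O(\log n\,(\log\log n)^2)$ rounds
(Theorem~\ref{thm:round}). The counts must be allowed to be polylogarithmic.

Our technique has two parts. In the first, each vertex cuts its $q$ options down
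to a weighted list of only $O(\log\log n)$ options, in such a way that no
expected count grows by much. This takes $O(\log n)$ rounds. Every ball of
logarithmic radius solves the problem for itself by brute force, and the vertices
average the answers. Averaging keeps the lists short only if all balls work with
the same lists, so the vertices first choose lists that almost all of the
relevant balls accept.

In the second part, we apply the first part again, now to the problem of giving
each vertex a time slot. The result is a schedule with
$O(\log n\,(\log\log n)^2)$ slots, each of which contains a very small share of
every constraint. The vertices of one slot can then make greedy choices at the
same time without coordinating. The number of slots is proportional to $\log n$
times the product of the two list lengths. This is why lists of logarithmic length
would not be enough.

Note that we do not reach $O(\log n)$ rounds with $O(\alpha)$ colors. Also, the
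known lower bound for a given $\alpha\ge 2$ is $\Omega(\log n/\log\alpha)$. Our
algorithm is therefore nearly optimal among bounds stated in terms of $n$, and for
each $\alpha\le\poly(\log n)$, but faster algorithms may exist for very large
$\alpha$.

\subsection{Related work}
Barenboim and Elkin~\cite{BE10} gave deterministic algorithms that use
$\lfloor(2+\eps)\alpha\rfloor+1$ colors in $O(\alpha\log n)$ rounds, and
$O(\alpha^2)$ colors in $O(\log n)$ rounds. They also derived the lower bound
above from Linial's~\cite{Lin92}. In~\cite{BE11} they introduced the approach of
partitioning the vertices into classes of smaller arboricity. They obtained
$O(\alpha)$ colors in $O(\alpha^{\eps}\log n)$ rounds and $O(\alpha^{1+\eps})$
colors in $O(\log\alpha\log n)$ rounds. Ghaffari and Kuhn~\cite{GK21} reduced
the time for about $(2+\eps)\alpha$ colors to $O(\log^3\alpha\log n)$. We use their
algorithm once the arboricity is polylogarithmic. On the randomized side, Ghaffari and
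Lymouri~\cite{GL17} obtained $O(\alpha)$ colors in
$O(\log n\cdot\min\{\log\log n,\log\alpha\})$ rounds.

For large $\alpha$, the best deterministic bound that we know of is
$\tilde O(\log^2 n)$, where $\tilde O$ hides $\poly(\log\log n)$ factors. It
comes from derandomizing the random partition by the method of Ghaffari, Harris
and Kuhn~\cite{GHK18}, using the network decomposition of Ghaffari and
Grunau~\cite{GG24}. Partition problems of this kind have been studied under the
name of {\em splitting}~\cite{GKM17,BGK+19}. The other general tool is local
rounding~\cite{GK21,FGG+23}, which rounds probabilities of order $1/q$ in about
$\log^2 q$ rounds and preserves a sum of pairwise terms. Ghaffari and
Grunau~\cite{GG26} recently lowered the exponent to $3/2$ in the case of
matchings. Local rounding by itself controls an average over the constraints, while we need
to control each of them.

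The work closest to ours in technique is the $O(\log n\,(\log\log n)^2)$-round
maximal matching algorithm of Brandt, Latypov and Schneider~\cite{BLS26}. They
fix a table of random candidates for each identifier and let every ball forbid a
few entries, so that any choice of the remaining entries is good for all small-diameter
vertex sets at once. Our Lemma~\ref{lemma:table} and the way we use it are their
argument, applied to a different bad event. Their algorithm then works with
$\Theta(\log n)$ proposals per vertex, under a guarantee that may fail for a
constant fraction of the vertices. We add two further rounds of selection, which
shorten the lists to $O(\log\log n)$ and give a guarantee for every constraint.

Several other ingredients are standard. Averaging the solutions that clusters
find for a linear program is due to Kuhn, Moscibroda and
Wattenhofer~\cite{KMW06}. Our weights are a deterministic counterpart of the
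exponential shifts of Miller, Peng and Xu~\cite{MPX13}. Replacing a mixed
strategy by a small sample is the idea of Alth\"ofer~\cite{Alt94} and of Lipton
and Young~\cite{LY94}. The repeated removal of half of the vertices
follows~\cite{BE10}, and the exponential potential in the last step follows
Raghavan~\cite{Rag88}.

\subsection{Organization}
Section~\ref{Sec:model} defines local packing problems, and
Section~\ref{Sec:prelim} collects notation and known facts. In
Section~\ref{Sec:sparse} we compute fractional solutions with small support, and
in Section~\ref{Sec:round} we round them. The coloring algorithm appears in
Section~\ref{Sec:color}. We close with open problems in
Section~\ref{Sec:conclusion}.

\section{Local Packing Problems: the model}\label{Sec:model}

\subsection{Model Definition}
We work in the LOCAL model~\cite{Lin92}. The network is a simple undirected graph
$G=(V,E)$ on at most $n$ vertices, with distinct identifiers that are bounded by a
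known polynomial in $n$. We identify each vertex with its identifier. In each
round, every vertex may send an arbitrary message to each neighbor and perform
arbitrary computation. All vertices know the numerical parameters of the problem.
We write $\Gamma(v)$ for the set of neighbors of $v$, and
$\Gamma^+(v)=\Gamma(v)\cup\{v\}$.

\begin{definition}[Local packing problem]
A {\em local packing problem of size $N$} consists of a network with
$V\subseteq[N]$, a number $q\le N$ of {\em options}, and at most $N$
{\em constraints}. A constraint is a set $A\subseteq\Gamma^+(h)\times[q]$, where
the vertex $h$ is called its {\em host} and knows $A$. The {\em mean} of $A$ is
$\mean(A)=|A|/q$.
\end{definition}

\begin{definition}[Load]
A {\em fractional assignment} $x$ on $U\subseteq V$ gives each $v\in U$ a
probability distribution $x_v$ on $[q]$. The {\em load} of a constraint $A$ is
\[
\load_x(A)=\sum_{(v,a)\in A,\ v\in U}x_v(a).
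\]
An {\em assignment} is a map $\sigma:V\to[q]$. Its load on $A$ is the number of
vertices $v$ with $(v,\sigma(v))\in A$.
\end{definition}

\subsection{Relationship with randomized rounding}
If each vertex picks a uniformly random option, then the expected load of $A$ is
$\mean(A)$. If all means are at most $\mu$, and $\mu$ is a large enough multiple of
$\eps^{-2}\log N$, then with high probability every load is at most
$\mean(A)+\eps\mu$. This is the guarantee that we reproduce, for somewhat larger
$\mu$.

Using the uniform distribution loses little generality. A vertex can emulate any
distribution whose probabilities are multiples of $1/q$ by treating several
options as the same outcome. There is also no bound on the number of constraints in
which a vertex occurs, other than $N$.

\section{Preliminaries}\label{Sec:prelim}
We write $[k]=\{1,\dots,k\}$, $\log$ for the logarithm to the base $2$, and
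$L=\lceil\log N\rceil$. Throughout, $N$ is larger than a suitable absolute
constant. The distance in $G$ is denoted $d(u,v)$, and $e(S)$ is the number of
edges inside $S\subseteq V$.

\begin{fact}[Chernoff bounds]\label{fact:chernoff}
Let $X$ be a sum of independent random variables with values in $[0,1]$, and let
$0<\delta\le1$. If $\mathbb{E}X\ge\nu$ then
$\Pr[X<(1-\delta)\nu]\le e^{-\delta^2\nu/2}$. If $\mathbb{E}X\le\nu$ then
$\Pr[X>(1+\delta)\nu]\le e^{-\delta^2\nu/3}$.
\end{fact}

\begin{fact}[\cite{NW64}]\label{fact:NW}
The arboricity of a graph is $\max_{|S|\ge2}\lceil e(S)/(|S|-1)\rceil$.
\end{fact}

It follows that if $\rho\ge1$ and $e(S)\le\rho|S|$ for all $S$, then the
arboricity is at most $\lceil\rho\rceil+1$. Indeed, $e(S)/(|S|-1)$ is at most
$\rho+\rho/(|S|-1)\le\rho+1$ when $|S|\ge\rho+1$, and at most $|S|/2\le\rho$
otherwise.

\begin{fact}\label{fact:GK}
Suppose that the vertices know an upper bound $a\ge1$ on the arboricity. Then
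\begin{enumerate}
\item for every constant $\delta>0$, a proper coloring with at most
$(2+\delta)a+1$ colors can be computed deterministically in
$O(\log^3(2a)\cdot\log n)$ rounds~\cite{GK21};
\item a proper coloring with $O(a^2)$ colors can be computed deterministically in
$O(\log n)$ rounds~\cite{BE10}.
\end{enumerate}
\end{fact}

Two of our algorithms average over balls, with the following weights.

\begin{definition}[Ball weights]
Let $V\subseteq[N]$ and $0<\delta\le1/10$, and put
$R=\lceil\delta^{-1}\ln(N/\delta)\rceil$. For each vertex $z$, let
$B(z)=\{v:d(z,v)\le R\}$. Let $w_z(v)=e^{-\delta d(z,v)}$ for $v\in B(z)$, and
$w_z(v)=0$ otherwise. Define
\[
W(v)=\sum_z w_z(v),\qquad \varphi_z(v)=w_z(v)/W(v).
\]
\end{definition}

Thus $\sum_z\varphi_z(v)=1$, and $v$ can compute all the numbers $\varphi_z(v)$
in $R$ rounds.

\begin{claim}\label{claim:weights}
For every vertex $h$ we have
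$\sum_z\max_{v\in\Gamma^+(h)}\varphi_z(v)\le1+5\delta$.
\end{claim}
\begin{proof}
Let $v\in\Gamma^+(h)$. If $d(z,h)\le R$ then $w_z(v)\le e^{\delta}w_z(h)$.
Otherwise $d(z,v)\ge R$, and so $w_z(v)\le\delta/N$. Since $W(h)\ge w_h(h)=1$, we get
\[
\sum_z\max_{v\in\Gamma^+(h)}w_z(v)\le e^\delta W(h)+\delta\le(e^\delta+\delta)W(h).
\]
The same inequality at a vertex $v\in\Gamma^+(h)$ shows that
$W(h)\le(e^\delta+\delta)W(v)$. Hence the sum in the claim is at most
$(e^\delta+\delta)^2\le1+5\delta$.
\end{proof}

\section{Sparse Fractional Assignments}\label{Sec:sparse}
The uniform fractional assignment puts load exactly $\mean(A)$ on each constraint
$A$, but it uses all $q$ options at every vertex. In this section we compute a
fractional assignment that has nearly the same loads and uses very few options.

\subsection{Overview of the algorithm}
We prove the following.

\begin{theorem}\label{thm:sparse}
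Let $L^{-2}\le\delta\le1/10$ and $\mu\ge L^{12}$, and put
$m=1+\lceil30\,\delta^{-1}\ln L\rceil$. Consider a local packing problem of size
$N$ in which all means are at most $\mu$. In $O(L/\delta)$ rounds, one can
deterministically compute a fractional assignment $x$ on $V$ such that each $x_v$
is supported on at most $m$ options, and every constraint $A$ satisfies
\[
\load_x(A)\le\mean(A)+18\delta\mu .
\]
\end{theorem}

Throughout this section,
\[
M=L^4,\qquad\theta=\mu/L^{10}\ge L^2 ,
\]
and the balls have radius $R=O(L/\delta)$. A {\em list} is a sequence of $m$
options, and a {\em deck} is a sequence of $M$ lists. If $v$ has a deck, we call
the pair $(v,i)$ a {\em card}, and say that it holds the $i$-th list of the deck.

The algorithm is shown in Figure~\ref{Fig:sparse}. Each vertex chooses first a
deck, then one list from the deck, and finally weights on that list. Before each
choice it consults all the balls that contain it. We write $\cA_z$ for the
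constraints whose hosts are within distance $R+1$ of $z$. These include all
constraints in which a vertex of $B(z)$ occurs.

\begin{figure}[t]
\begin{center}
\fbox{\begin{minipage}{5.8in}\small
\textsc{Sparsify}\\
Input: a local packing problem, $\mu$ and $\delta$\\
Output: a distribution $x_v$ for each vertex $v$
\begin{enumerate}\itemsep0pt
\item Each $z$ forbids a few entries in the table of each $v\in B(z)$.\\
Each $v$ takes a deck from its table that no $z$ forbids.
\item Each $z$ rejects fewer than $\delta M$ cards of each $v\in B(z)$.\\
Each $v$ takes the card whose rejecting vertices $z$ have the least total weight $\varphi_z(v)$.
\item Each $z$ finds a fractional assignment $x^z$ on the vertices of $B(z)$ whose
chosen cards it did not reject, using only the chosen lists.\\
Each $v$ outputs the weighted average of the distributions $x^z_v$.
\end{enumerate}
\end{minipage}}
\end{center}
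\caption{Computing a sparse fractional assignment}\label{Fig:sparse}
\end{figure}

The first two phases make sure that the linear programs of Phase $3$ are
feasible. As we will see, if one of them is infeasible, then there is a short
sequence of constraints under which many lists consist only of overpriced
options. The next definition describes these obstructions. By a {\em family} we
mean a sequence of at most $N$ subsets of $[N]\times[q]$, each of mean at most
$\mu$. In particular, each $\cA_z$ is a family.

\begin{definition}[Tests]
A {\em test} of length $t\ge1$ for a family $\cA$ is a sequence
$\cT=(A_1,\dots,A_t)$ of members of $\cA$, with repetitions allowed. The
{\em price} of option $a$ at $v$, and the average price at $v$, are
\[
\pi_v(a)=|\{j:(v,a)\in A_j\}|,\qquad \bar\pi_v=\frac1q\sum_{a\in[q]}\pi_v(a).
\]
A list at $v$, or a card holding it, is {\em expensive} for $\cT$ if all its
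entries $a$ satisfy $\pi_v(a)>(1+\delta)\bar\pi_v$.
\end{definition}

Observe that $\sum_v\bar\pi_v=\sum_j\mean(A_j)\le t\mu$.

\subsection{Phase 1: choosing the decks}
We want decks in which few cards can be made expensive by short tests.

\begin{definition}[Bad decks]
Let $U\subseteq[N]$ be nonempty, and suppose that each $v\in U$ has a deck. These
decks are {\em bad} for $\cA$ if there are tests $\cT_1,\dots,\cT_k$ for $\cA$, of
lengths $t_1,\dots,t_k$, and pairwise disjoint sets $Z_1,\dots,Z_k$ of cards of
vertices in $U$, such that
\begin{enumerate}
\item for each $j$, all cards in $Z_j$ are expensive for $\cT_j$, and
$|Z_j|\ge\theta t_j$;
\item $\sum_j|Z_j|\ge\delta M|U|/2$.
\end{enumerate}
\end{definition}

\begin{claim}\label{claim:bad}
Fix $\cA$ and $U$. If all entries of all decks are independent and uniform in
$[q]$, then the decks are bad for $\cA$ with probability at most $N^{-7|U|}$.
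\end{claim}
\begin{proof}
Fix a test of length $t$. By Markov's inequality, a uniform option $a$ satisfies
$\pi_v(a)>(1+\delta)\bar\pi_v$ with probability at most $1/(1+\delta)$. Such an
option has price at least $1$, so this probability is also at most $\bar\pi_v$.
Therefore a card $c$ of $v$ is expensive with probability
\[
p(c)\le(1+\delta)^{-(m-1)}\,\bar\pi_v\le L^{-15}\,\bar\pi_v ,
\]
where we used $\ln(1+\delta)\ge\delta/2$. Summing over all cards gives
$\sum_cp(c)\le ML^{-15}t\mu=\theta t/L$. For an integer $s\ge\theta t$, it follows that
\[
\sum_{|Z|=s}\ \prod_{c\in Z}p(c)\le\frac{(\theta t/L)^s}{s!}\le(e/L)^s\le16^{-s}.
\]
There are at most $(N+1)^{s/\theta}\le2^s$ tests of length at most $s/\theta$. So the
sum of $\prod_{c\in Z}p(c)$, over all such tests and all sets $Z$ of $s$ cards, is
at most $8^{-s}$.

Now fix positive integers $s_1,\dots,s_k$ with sum $s$. Distinct cards are
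independent and the sets $Z_j$ are disjoint. Hence the probability that condition
$1$ can be met with $|Z_j|=s_j$ for all $j$ is at most $\prod_j8^{-s_j}=8^{-s}$.
There are $2^{s-1}$ ways to write $s$ as an ordered sum of positive integers. With
$s_0=\delta M|U|/2\ge L^2|U|/2$, the decks are thus bad with probability at most
\[
\sum_{s\ge s_0}2^{s-1}8^{-s}\le4^{-s_0}\le2^{-L^2|U|}\le N^{-7|U|}.\qedhere
\]
\end{proof}

We remove the randomness as in~\cite{BLS26}. Suppose that each $v\in[N]$ has a
{\em table} of $N^5$ decks. A {\em selection} consists of a nonempty set
$U\subseteq[N]$ and one table entry for each $v\in U$. It is bad if these decks are
bad. Two selections are {\em disjoint} if they share no table entry.

\begin{lemma}\label{lemma:table}
There are tables, depending only on $N$, $q$, $\mu$ and $\delta$, such that no
family has more than $2N^3$ pairwise disjoint bad selections.
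\end{lemma}
\begin{proof}
Fill the tables independently and uniformly at random, and fix a family. There are at most
$N^{6u}$ selections with $|U|=u$. By Claim~\ref{claim:bad}, the expected number of
bad selections is at most $\sum_{u\ge1}N^{-u}\le1/2$. Disjoint selections are bad
independently, so $k$ pairwise disjoint bad selections exist with probability at
most $2^{-k}$. The number of families is at most $(2^{N^2}+1)^N\le2^{2N^3}$. A
union bound with $k=2N^3+1$ completes the proof.
\end{proof}

All vertices find the same tables by exhaustive search, without communicating.
Each $z$ learns $\cA_z$, takes a maximal collection of pairwise disjoint selections
that are bad for $\cA_z$, and forbids to the vertices of $B(z)$ all table entries
that occur in this collection. In this way $z$ forbids at most $2N^3$ entries of
each table. A vertex $v$ is therefore denied at most $2N^4<N^5$ entries in total, and it
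takes the first entry that remains. By maximality we obtain the following.

\begin{corollary}\label{cor:decks}
For every vertex $z$ and every nonempty $U\subseteq B(z)$, the chosen decks of the
vertices in $U$ are not bad for $\cA_z$.
\end{corollary}

\subsection{Phase 2: choosing the lists}
Each vertex $z$ now learns the decks in $B(z)$. Corollary~\ref{cor:decks} says
that few cards are troublesome on average over any set of vertices. We turn this
into a bound for each single vertex.

\begin{lemma}\label{lemma:reject}
The vertex $z$ can {\em reject} fewer than $\delta M$ cards of each $v\in B(z)$ so
that the following holds. For every test for $\cA_z$, of any length $t$, fewer than
$t\mu/L^9$ of the unrejected cards of vertices in $B(z)$ are expensive.
\end{lemma}
\begin{proof}
Let $U_0=B(z)$. As long as $U_i$ is nonempty, we perform the following stage. At the
start of the stage no card is marked. While there is a test, of some length $t$,
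for which at least $\theta t$ unmarked cards of vertices in $U_i$ are expensive, we
mark these cards. The sets marked in this way are disjoint and satisfy condition
$1$ in the definition of bad decks. By Corollary~\ref{cor:decks}, fewer than
$\delta M|U_i|/2$ cards are marked in total.

Let $U_{i+1}$ consist of the vertices of $U_i$ with at least $\delta M$ marked
cards. Then $|U_{i+1}|<|U_i|/2$. For each vertex of $U_i\setminus U_{i+1}$, we reject
exactly those of its cards that were marked in this stage.

Since $|U_0|\le2^L$, there are at most $L$ stages. Consider a test of length $t$.
The unrejected cards of vertices in $U_i\setminus U_{i+1}$ were unmarked at the
end of stage $i$, so fewer than $\theta t$ of them are expensive. Summing over the
stages gives fewer than $L\theta t=t\mu/L^9$.
\end{proof}

For a card $(v,i)$, consider the sum of $\varphi_z(v)$ over the vertices $z$ that reject
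it. The average of this sum over $i\in[M]$ is less than $\delta$. The vertex $v$
chooses a card for which the sum is smallest, and from now on uses only the list
on that card. Let $U_z$ be the set of vertices in $B(z)$ whose chosen card is not
rejected by $z$. Then every $v$ satisfies
\begin{equation}\label{eq:accept}
\sum_{z:\,v\in U_z}\varphi_z(v)>1-\delta .
\end{equation}

\subsection{Phase 3: choosing the weights}
The next lemma is the reason for our definition of tests.

\begin{lemma}\label{lemma:LP}
For every $z$ there is a fractional assignment $x^z$ on $U_z$ such that each
$x^z_v$ is supported on the list of $v$, and
$\load_{x^z}(A)\le\mean(A)+6\delta\mu$ for every constraint $A$.
\end{lemma}
\begin{proof}
Constraints outside $\cA_z$ have load $0$, so we consider only $\cA_z$. Suppose that
no such assignment exists. By the minimax theorem, there is a probability
distribution $p$ on $\cA_z$ such that every fractional assignment $x$ on $U_z$ that
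is supported on the lists satisfies
\[
\sum_Ap_A\,\load_x(A)>\mu_p+6\delta\mu,\qquad\text{where }\
\mu_p=\sum_Ap_A\,\mean(A)\le\mu .
\]
Put $P_v(a)=\sum_{A\ni(v,a)}p_A$ and $\bar P_v=\frac1q\sum_aP_v(a)$, and note that
$\sum_v\bar P_v=\mu_p$. For $v\in U_z$, let $y_v\le1$ be the minimum of $P_v(a)$ over the list
of $v$. Letting each vertex take its minimizer, we see that
\[
\sum_{v\in U_z}y_v>\mu_p+6\delta\mu .
\]
The vertices with $y_v\le(1+4\delta)\bar P_v$ contribute at most
$\mu_p+4\delta\mu$ to this sum. Those with $y_v\le1/N$ contribute at most
$1\le\delta\mu$. So the remaining vertices contribute more than $\delta\mu$. Their
values $y_v$ lie in the $L$ intervals $(\tau,2\tau]$ with
$\tau\in\{2^{-1},\dots,2^{-L}\}$. Hence there are such a $\tau$ and a set
$S\subseteq U_z$ with
\[
|S|>\frac{\delta\mu}{2\tau L},\qquad\text{and}\qquad
y_v>\tau,\quad y_v>(1+4\delta)\bar P_v\quad\text{for all }v\in S .
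\]

Draw a test of length $t=\lceil18L/(\delta^2\tau)\rceil$ by sampling its members
independently from $p$. Let $v\in S$, and let $a$ be on the list of $v$. Both
$\pi_v(a)$ and $\bar\pi_v$ are sums of $t$ independent random variables with values in
$[0,1]$. Their expectations are $tP_v(a)\ge ty_v$ and $t\bar P_v\le ty_v/(1+4\delta)$.
By Fact~\ref{fact:chernoff}, each of the inequalities
\[
\pi_v(a)\ge(1-\delta)\,ty_v,\qquad\bar\pi_v\le\frac{1+\delta}{1+4\delta}\,ty_v
\]
fails with probability at most $e^{-\delta^2t\tau/6}\le N^{-3}$. There are at most
$N(q+1)<N^3$ such inequalities, so some test satisfies all of them. Since
$(1-\delta)(1+4\delta)>(1+\delta)^2$, the list of every $v\in S$ is expensive for
this test. On the other hand, $t\le19L/(\delta^2\tau)$ and $\delta\ge L^{-2}$ give
\[
\frac{|S|}{t}>\frac{\delta^3\mu}{38L^2}\ge\frac{\mu}{L^9}.
\]
The chosen cards of the vertices in $S$ are not rejected by $z$, so this
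contradicts Lemma~\ref{lemma:reject}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Each $z$ learns the chosen cards in $B(z)$, computes $x^z$, and sends $x^z_v$ to each
$v\in U_z$. The vertex $v$ outputs
\[
x_v=\frac{\sum_{z:\,v\in U_z}\varphi_z(v)\,x^z_v}{\sum_{z:\,v\in U_z}\varphi_z(v)} .
\]
This is a distribution on its list. Let $A$ be a constraint with host $h$. By
\eqref{eq:accept}, Lemma~\ref{lemma:LP} and Claim~\ref{claim:weights},
\begin{align*}
\load_x(A)&\le\frac1{1-\delta}\sum_z\Big(\max_{v\in\Gamma^+(h)}\varphi_z(v)\Big)\load_{x^z}(A)\\
&\le\frac{1+5\delta}{1-\delta}\,\big(\mean(A)+6\delta\mu\big)\\
&\le\mean(A)+18\delta\mu .
\end{align*}
The last step uses $(1+5\delta)/(1-\delta)\le1+7\delta$, $\mean(A)\le\mu$ and
$\delta\le1/10$. Each phase consists of a constant number of exchanges over
distance $O(R)$, so the algorithm takes $O(L/\delta)$ rounds.
\end{proof}

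\section{Rounding Local Packing Problems}\label{Sec:round}
If each vertex simply takes its heaviest option in Theorem~\ref{thm:sparse}, the
loads grow by a factor of at most $m$. In this section we avoid that loss.

\subsection{Our main result}

\begin{theorem}\label{thm:round}
Let $1/L\le\eps\le1$ and $\mu\ge L^{20}$. Consider a local packing problem of size
$N$ in which all means are at most $\mu$. In
$O(\eps^{-4}\log N\,(\log\log N)^2)$ rounds, one can deterministically compute an
assignment $\sigma$ such that every constraint $A$ satisfies
\[
\load_\sigma(A)\le\mean(A)+\eps\mu .
\]
\end{theorem}

For example, consider the constraints $\Gamma(v)\times\{c\}$, for $v\in V$ and
$c\in[q]$, in a graph of maximum degree $\Delta$. If $\Delta/q\ge L^{20}$, the theorem
partitions the vertices into $q$ classes so that each vertex has at most
$(1+\eps)\Delta/q$ neighbors in every class.

We prove the theorem in two phases. Phase $1$ divides the vertices among time
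slots, and Phase $2$ lets them choose greedily, one slot at a time. Put
$\delta=\eps/40$, so that $L^{-2}\le\delta\le1/40$.

\subsection{Phase 1: computing a schedule}
We apply Theorem~\ref{thm:sparse} with this $\delta$, and let $m$ be as in that
theorem. Each vertex then discards the options of weight less than $\delta/m$ and
rescales the other weights to sum to $1$. This multiplies weights by at most
$1/(1-\delta)$. The resulting fractional assignment $x$ has all its positive weights
at least $\delta/m$, and
\begin{equation}\label{eq:frac}
\load_x(A)\le\frac{\mean(A)+18\delta\mu}{1-\delta}\le\mean(A)+20\delta\mu\le\tfrac32\mu .
\end{equation}
Let $V(A)$ be the set of vertices $v$ such that $x_v(a)>0$ for some $(v,a)\in A$.
By \eqref{eq:frac}, we have $|V(A)|\le2\mu m/\delta$.

\begin{lemma}\label{lemma:schedule}
In $O(L)$ further rounds, $V$ can be partitioned into slots $V_1,\dots,V_T$, with
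$T=O(\delta^{-4}L\log^2L)$, such that $|V(A)\cap V_t|\le\delta^2\mu/L$ for all $A$
and all $t\in[T]$.
\end{lemma}
\begin{proof}
Let $L'=\lceil\log N^2\rceil\le2L$, and put
\[
m'=1+\lceil600\ln L'\rceil,\qquad T=\Big\lceil\frac{4mm'L}{\delta^3}\Big\rceil,\qquad
\mu'=\frac{2\mu m}{\delta T}.
\]
Then $T=O(\delta^{-4}L\log^2L)$, and in particular $T\le N$. Consider the local packing
problem with options $[T]$ and constraints $V(A)\times\{t\}$, where
$V(A)\times\{t\}$ has the same host as $A$. It has size $N^2$, and all its means are at
most $\mu'$. Moreover,
\[
\mu'\ge\frac{\delta^2\mu}{4m'L}\ge\frac{\mu}{L^6}\ge(L')^{12}.
\]
So Theorem~\ref{thm:sparse} applies to this problem with accuracy $1/20$. It gives a
fractional assignment with supports of size at most $m'$ and loads at most $2\mu'$.
Each vertex joins a slot of largest weight, and this weight is at least $1/m'$. Hence
$|V(A)\cap V_t|\le2m'\mu'\le\delta^2\mu/L$.
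\end{proof}

\subsection{Phase 2: greedy choices within a slot}
Put $\lambda=L/(\delta\mu)$. For each constraint $A$ and each slot $t$, let
\[
f_A(t)=\sum_{(v,a)\in A,\ v\in V_t}x_v(a),
\]
and let $\ell_A(t)$ be the number of vertices $v\in V_t$ with $(v,\sigma(v))\in A$.
The host of $A$ keeps the quantity
\[
\Phi_A(t)=\exp\Big(\lambda\sum_{s\le t}\big(\ell_A(s)-(1+\delta)f_A(s)\big)\Big),
\]
starting from $\Phi_A(0)=1$. The algorithm is shown in Figure~\ref{Fig:greedy}. Each
slot takes a constant number of rounds.

\begin{figure}[t]
\begin{center}
\fbox{\begin{minipage}{5.8in}\small
\textsc{Greedy Rounding}\\
Input: the fractional assignment $x$ and the slots $V_1,\dots,V_T$\\
Output: an option $\sigma(v)$ for each vertex $v$\\[4pt]
For $t$ from $1$ to $T$:
\begin{enumerate}\itemsep0pt
\item The host of each $A$ sends $A$ and
$g_A=\Phi_A(t-1)\,e^{-(1+\delta)\lambda f_A(t)}$ to its neighbors.
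\item Each $v\in V_t$ lets $\sigma(v)$ be an option $a$ with $x_v(a)>0$ that
minimizes $\sum_{A\ni(v,a)}g_A$.
\item The hosts learn these choices and compute $\Phi_A(t)$.
\end{enumerate}
\end{minipage}}
\end{center}
\caption{Rounding along the schedule}\label{Fig:greedy}
\end{figure}

\begin{claim}\label{claim:potential}
For every $t\in[T]$ we have $\sum_A\Phi_A(t)\le\sum_A\Phi_A(t-1)$.
\end{claim}
\begin{proof}
Only vertices of $V(A)$ can add load to $A$. So Lemma~\ref{lemma:schedule} gives
$\lambda\ell_A(t)\le\delta$, whatever the vertices of $V_t$ choose. Since
$e^u\le1+(1+\delta)u$ for $0\le u\le\delta$, we have
\[
\Phi_A(t)=g_A\,e^{\lambda\ell_A(t)}\le g_A\big(1+(1+\delta)\lambda\ell_A(t)\big).
\]
For each $v\in V_t$, the minimum in step $2$ is at most the average with respect to $x_v$.
Summing over $v\in V_t$ gives $\sum_Ag_A\ell_A(t)\le\sum_Ag_Af_A(t)$. Therefore
\[
\sum_A\Phi_A(t)\le\sum_Ag_A\big(1+(1+\delta)\lambda f_A(t)\big)
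\le\sum_Ag_A\,e^{(1+\delta)\lambda f_A(t)}=\sum_A\Phi_A(t-1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
By Claim~\ref{claim:potential}, $\Phi_A(T)\le N$ for every $A$. Taking logarithms and
using \eqref{eq:frac}, we get
\[
\load_\sigma(A)\le(1+\delta)\,\load_x(A)+\frac{\ln N}{\lambda}
\le\mean(A)+23\delta\mu\le\mean(A)+\eps\mu .
\]
The total number of rounds is $O(L/\delta+T)=O(\eps^{-4}L\log^2L)$.
\end{proof}

\section{Arboricity Coloring}\label{Sec:color}
We now return to coloring. As usual for this problem, the vertices know an upper
bound $\alpha\le n$ on the arboricity.

\subsection{Our main result}

\begin{theorem}\label{thm:color}
For every constant $\eps>0$ there is a deterministic LOCAL algorithm that properly
colors any $n$-vertex graph of arboricity at most $\alpha$ with at most
$(2+\eps)\alpha+1$ colors, in $O(\log n\,(\log\log n)^3)$ rounds.
\end{theorem}

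We may assume that $\eps\le1$. Let $\delta=1/\lceil100/\eps\rceil$. Choose
$N=\poly(n)$ at least as large as the identifiers, $n^2/\delta$ and
$2^{1/\delta^2}$. If $\alpha<L^{20}$, the theorem follows directly from
Fact~\ref{fact:GK}. Otherwise, put
\[
q=\lfloor\alpha/L^{20}\rfloor,\qquad k=\alpha/q\in[L^{20},2L^{20}].
\]
We will partition $V$ into $q$ classes of arboricity about $k$, and color each class
with its own palette. To express the partition as a packing problem, we first
divide each edge between its two endpoints.

\subsection{Phase 1: a fractional orientation}

\begin{claim}\label{claim:orient}
In $O(\log n)$ rounds, each vertex $v$ can compute numbers
$y(v,u)\in\{0,\delta,2\delta,\dots,1\}$, for $u\in\Gamma(v)$, such that
$\sum_uy(v,u)\le\alpha$ for every $v$, and $y(v,u)+y(u,v)\ge1-7\delta$ for every
edge $uv$.
\end{claim}
\begin{proof}
We use the ball weights with parameter $\delta$. Each $z$ partitions the edges
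inside $B(z)$ into $\alpha$ forests and orients each tree toward a root. All
out-degrees in this orientation are at most $\alpha$. Let $\hat y(v,u)$ be the sum of
$\varphi_z(v)$ over the vertices $z$ that orient $uv$ from $v$ to $u$. Then
$\hat y(v,u)\le1$ and $\sum_u\hat y(v,u)\le\alpha$. If both $\varphi_z(u)$ and
$\varphi_z(v)$ are positive, then $z$ orients the edge $uv$. So
Claim~\ref{claim:weights} gives
\[
\hat y(v,u)+\hat y(u,v)\ge\sum_z\min\{\varphi_z(u),\varphi_z(v)\}
=2-\sum_z\max\{\varphi_z(u),\varphi_z(v)\}\ge1-5\delta .
\]
We obtain $y$ by rounding $\hat y$ down to a multiple of $\delta$.
\end{proof}

\subsection{Phase 2: splitting into sparse classes}

\begin{lemma}\label{lemma:classes}
In $O(\log n\,(\log\log n)^2)$ rounds, $V$ can be partitioned into $q$ classes,
each of which induces a graph of arboricity at most $(1+10\delta)k$.
\end{lemma}
\begin{proof}
For $v\in V$, $c\in[q]$ and $j\in[1/\delta]$, let $v$ host the constraint
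\[
A_{v,c,j}=\{(u,c):u\in\Gamma(v),\ y(v,u)\ge j\delta\}.
\]
There are at most $n^2/\delta\le N$ constraints. Put $\mu=k/\delta\ge L^{20}$. For all
$v$ and $c$ we have
\[
\sum_j\mean(A_{v,c,j})=\frac1{\delta q}\sum_{u\in\Gamma(v)}y(v,u)\le\mu .
\]
In particular, every mean is at most $\mu$. We apply Theorem~\ref{thm:round} with
error $\delta^2\ge1/L$, and let the classes be the sets $\sigma^{-1}(c)$. Then for
all $v$ and $c$,
\[
\sum_{u\in\Gamma(v),\ \sigma(u)=c}y(v,u)=\delta\sum_j\load_\sigma(A_{v,c,j})
\le\delta\Big(\mu+\frac1\delta\cdot\delta^2\mu\Big)=(1+\delta)k .
\]
If $S$ is contained in one class, it follows that
\[
(1-7\delta)\,e(S)\le\sum_{v\in S}\ \sum_{u\in S\cap\Gamma(v)}y(v,u)\le(1+\delta)k|S| .
\]
Since $\delta\le1/100$, this gives $e(S)\le(1+9\delta)k|S|$. By the remark after
Fact~\ref{fact:NW}, the arboricity of each class is at most
$(1+9\delta)k+2\le(1+10\delta)k$.
\end{proof}

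\subsection{Phase 3: coloring the classes}

\begin{proof}[Proof of Theorem~\ref{thm:color}]
We run the first algorithm of Fact~\ref{fact:GK} on all classes in parallel, with
disjoint palettes. Since $k=O(\log^{20}n)$, this takes
$O(\log n\,(\log\log n)^3)$ rounds. Each class uses at most
$(2+\delta)(1+10\delta)k+1\le(2+23\delta)k$ colors. The total number of colors is
at most $(2+23\delta)kq\le(2+\eps)\alpha$.
\end{proof}

\subsection{Discussions}
Both sources of $\log\log n$ factors can be removed at the price of more colors.

\begin{corollary}
A graph of arboricity at most $\alpha$ can be properly colored with
$O(\alpha\log^{21}n)$ colors deterministically in $O(\log n)$ rounds.
\end{corollary}
\begin{proof}
Take $\eps=1$ above. If $\alpha<L^{20}$, use the second algorithm of
Fact~\ref{fact:GK}. Otherwise, in the proof of Lemma~\ref{lemma:classes}, apply
Theorem~\ref{thm:sparse} with accuracy $1/20$ instead of Theorem~\ref{thm:round},
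and let each vertex take its heaviest option. This takes $O(\log n)$ rounds. All loads
are now $O(k\log L)$, so the same calculation shows that each class has arboricity
$O(k\log L)$. The second algorithm of Fact~\ref{fact:GK} then uses
$O(qk^2\log^2L)=O(\alpha\log^{21}n)$ colors in total.
\end{proof}

\section{Concluding Remarks and Open Problems}\label{Sec:conclusion}
We have shown that random choices which only need to keep local counts small can
be made deterministically in nearly logarithmic time, and that this gives a nearly
optimal algorithm for coloring with $(2+\eps)\alpha+1$ colors. It remains open
whether $O(\alpha)$ colors can be reached in $O(\log n)$ rounds. We made no
attempt to optimize the exponent $20$ in Theorem~\ref{thm:round}, but our schedule
does not reach the Chernoff threshold $\mu=\Theta(\log N)$. Finally, our
algorithms rely on large messages and on tables found by exhaustive search. We do
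not know whether the same running time is possible with $O(\log n)$-bit messages,
or with polynomial-time local computation.

\end{document}
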